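# Quasiconformal removability in space: sets of positive volume and the failure of the Sobolev criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two problems on removable sets for quasiconformal homeomorphisms of $\mathbb R^n$, $n\ge3$. First, no compact set of positive volume is removable. Second, there is a removable compact set that is not removable for continuous $W^{1,n}$ functions. Thus the planar characterizations of removability by Sobolev functions and by extremal distances fail in every higher dimension.

## 1. Introduction

A homeomorphism $f$ defined on an open subset of $\mathbb R^n$ is *$K$-quasiconformal* if $f\in W^{1,n}_{\rm loc}$ and $|Df|^n\le K|J_f|$ a.e. A compact set $E\subset\mathbb R^n$ is

- *QC-removable* if every homeomorphism of $\mathbb R^n$ that is quasiconformal off $E$ is quasiconformal;
- *$W^{1,p}$-removable* if every continuous function on $\mathbb R^n$ that lies in $W^{1,p}(\mathbb R^n\setminus E)$ lies in $W^{1,p}(\mathbb R^n)$.

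We write $|E|$ for Lebesgue measure, $|A|$ for the operator norm of a matrix, and $H(A)=|A||A^{-1}|$ for its linear dilatation.

### Previous results

**Positive volume.** Planar sets of positive area are non-removable, by the measurable Riemann mapping theorem. That theorem has no analogue for $n\ge3$. There, non-removability was known for special sets, such as products of a Cantor set with a cube, Bishop's totally disconnected example [Bi98], and Sierpiński spaces [NW].

Ntalampekos and Wu [NW] record as open whether all sets of positive volume are non-removable. Their Question 1 asks for more: a homeomorphism, quasiconformal off $E$, that maps $E$ or a subset of positive measure to a null set. For the plane, see Kaufman and Wu [KW]. Sets of positive volume are known to be non-removable for $W^{1,p}$, $p<\infty$ [N19, Theorem 1.3].

**Sobolev functions.** A $W^{1,n}$-removable set is QC-removable. The converse is a problem going back to Bishop [Bi94] and Jones and Smirnov [JS].

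Ntalampekos introduced *CNED sets*. These are the sets $E$ for which the modulus of the curves joining two disjoint continua is unchanged when one keeps only the curves meeting $E$ in a countable set. He proved that closed CNED sets are $W^{1,n}$-removable [N24, Theorem 1.4], and asked whether they coincide with the QC-removable sets in $\mathbb R^n$ [N24, §1.5]. It is now known that compact CNED sets and $W^{1,n}$-removable sets coincide for all $n$, and that in the plane they are exactly the QC-removable sets; see [N26] and the references there. To our knowledge the last equivalence was open for $n\ge3$.

### New results

**Theorem 1.** *Let $n\ge2$, let $E\subset\mathbb R^n$ be compact with $|E|>0$, and let $\eta>0$. There is a homeomorphism $f$ of $\mathbb R^n$ that is not quasiconformal, but is a $C^\infty$ diffeomorphism with $H(Df)\le e^\eta$ off $E$. One can arrange either of the following.*

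*(a) $f$ maps a subset of full measure in $E$ to a null set.*

*(b) $f$ is of David type: $f\in W^{1,p}_{\rm loc}$ and $\exp(p|Df|^n/J_f)\in L^1_{\rm loc}$ for every $1\le p<\infty$.*

Part (a) answers the subset form of the question of Ntalampekos and Wu. We do not treat the form with all of $E$, which fails when $E$ has interior. For $n\ge3$ one cannot take $\eta=0$: apply Liouville's theorem to a nowhere dense $E$ with connected complement.

**Theorem 2.** *Let $n\ge3$, and let $\omega$ be a gauge function with $\omega(r)/r^{n-1}\to0$ as $r\to0$. There is a totally disconnected compact set $E\subset\mathbb R^n$ with $\mathcal H^\omega(E)=0$ that is QC-removable, but is not $W^{1,p}$-removable for any $1\le p<\infty$. In particular, $E$ is not CNED.*

The size is optimal, since sets of $\sigma$-finite $\mathcal H^{n-1}$ measure are CNED [N24].

Theorem 1 rests on the following substitute for the Beltrami equation.

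**Theorem 3.** *Let $n\ge2$ and $\eta>0$. Let $f_0$ be a $C^\infty$ diffeomorphism of $\mathbb R^n$ equal to the identity outside the unit ball. There is $C=C(f_0,\eta)$ such that, for every bounded open $U$ with $|U|\le1/C$, some $C$-bi-Lipschitz homeomorphism $f$ of $\mathbb R^n$ satisfies:*

1. *$f$ is the identity outside the unit ball;*
2. *$f$ is $C^\infty$ on $U$, and $H(Df)\le e^\eta$ at every point of $U$;*
3. *$|\{f\ne f_0\}|\le C|U|$.*

### Method

The passage from Theorem 3 to Theorem 1 draws on Zakeri's construction of David maps [Za]. He modifies a map successively inside nested sets, leaves it unchanged outside the current set, and pays for growing dilatation with rapidly shrinking measure. His nested sets are prescribed unions of squares. Theorem 3 also uses nested sets, but we build them backwards from the arbitrary set $U$, and we choose modifications that lower the dilatation on the next set of the nest. The function in Theorem 2 is built by the same nested scheme.

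The modifications use corrugations in the manner of Nash [Na], and a rank-one concavity of the kind Iwaniec found for the linear dilatation [Iw]. They also use a convex function adapted to a small set (Lemma 5). Related convex functions appear in the recent solution of Laczkovich's problem [La], and we claim no novelty for that lemma. Removability in Theorem 2 comes from linking, which Hencl and Malý [HM] used for another problem on Sobolev homeomorphisms.

## 2. Prescribing gradients on thin sets

For a bounded open set $V$, put $d_V(x)=\operatorname{dist}(x,\mathbb R^n\setminus V)$. Let $\rho_V$ be a regularized distance [St, Ch. VI], extended by zero. It is smooth on $V$, and
$$c\,d_V\le\rho_V\le d_V,\qquad |D^k\rho_V|\le C_kd_V^{1-k},$$
with constants independent of $V$.

We use the following elementary fact. If a continuous map vanishes off an open set and is locally Lipschitz on it with derivative bounded by $M$, then it is $M$-Lipschitz on $\mathbb R^n$.

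An open set $W\subset V$ is *$\varepsilon$-thin in $V$* if
$$|W\cap B(x,2d_V(x))|\le\varepsilon\,|B(x,2d_V(x))|\qquad\text{for all }x\in V.$$

**Lemma 4.** *Let $0<\varepsilon<1$. Every bounded open $W$ is $\varepsilon$-thin in some bounded open $V$ with $|V|\le 5^n|W|/\varepsilon$.*

*Proof.* Let $V$ be the union of the open balls $B$ with $|B\cap W|>\varepsilon|B|$. It is bounded and contains $W$. The Vitali covering lemma gives the bound on $|V|$. For $x\in V$, the ball $B(x,2d_V(x))$ is not contained in $V$, so it is not one of these balls. ∎

**Lemma 5.** *For every bounded open $W$ there is $\psi\in C^{1,1}(\mathbb R^n)$ with $|\nabla\psi|\le C(n)|W|^{1/n}$, with $0\le D^2\psi\le I$ a.e., and with $\operatorname{tr}D^2\psi\ge1$ a.e. in $W$.*

*Proof.* Assume $W\neq\emptyset$, and choose $R$ with $|B(0,R)|=2|W|$. By the theorems of Brenier and McCann [Vi, Theorems 2.12 and 4.8], there is a convex function $u$ with $|\nabla u|\le R$ and $\det D^2u=2$ a.e. in $W$. Here $D^2u$ is the Alexandrov Hessian.

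Replace $u$ by the supremum of its affine minorants of slope at most $R$. This leaves $u$ unchanged on $W$ and makes it $R$-Lipschitz on $\mathbb R^n$.

Let $\Gamma$ be the convex envelope of $g=|x|^2/2-u$, and put $\psi=|x|^2/2-\Gamma$. Then
$$\psi(x)=\sup\sum_it_i\Big(u(x+y_i)-\tfrac12|y_i|^2\Big),$$
where the supremum is over finite convex combinations with $\sum t_iy_i=0$. Hence $\psi$ is finite, convex and $R$-Lipschitz, and $\psi\ge u$. Since $|x|^2/2-\psi$ is also convex, $\psi\in C^{1,1}$ and $0\le D^2\psi\le I$.

Take $x\in W$ at which $u$ and $\psi$ have second-order expansions and $\det D^2u(x)=2$. If $\psi(x)=u(x)$, then $0\le D^2u(x)\le D^2\psi(x)\le I$, which is impossible. So $\Gamma(x)<g(x)$.

Suppose $D^2\Gamma(x)$ is positive definite, and let $\ell$ be the affine function tangent to $\Gamma$ at $x$. Then $\Gamma>\ell$ away from $x$, so $g>\ell$ everywhere. As $g$ grows quadratically, $g\ge\ell+c$ for some $c>0$. Hence $\Gamma\ge\ell+c$, which is false at $x$. Therefore $D^2\Gamma(x)$ is singular, and $D^2\psi(x)$ has the eigenvalue $1$. ∎

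**Definition.** A compact set $\mathcal Y$ of $q\times n$ matrices is *available*, with constant $M\ge1$, if the following holds. For each $\tau\in(0,1)$ there are $\varepsilon\in(0,1)$ and $M_1,M_2,\dots$ such that, whenever $W$ is $\varepsilon$-thin in $V$, some $M$-Lipschitz map $w:\mathbb R^n\to\mathbb R^q$ satisfies:

- $|w|\le\tau d_V$ on $\mathbb R^n$;
- $w$ is smooth on $W$, and $|D^kw|\le M_kd_W^{1-k}$ there for all $k\ge1$;
- $\operatorname{dist}(Dw,\mathcal Y)\le\tau$ at every point of $W$.

**Lemma 6.** *The following sets are available, for any fixed $\xi\in\mathbb R^n\setminus\{0\}$:*
$$\mathcal P=\{Y=Y^T:\ 0\le Y\le I,\ \operatorname{tr}Y\ge1\},\qquad 
\mathcal C_\xi=\left\{\begin{pmatrix}S\\S^2-1\end{pmatrix}\xi^T:\ |S|\le2\right\}.$$

*Proof for $\mathcal P$.* Take a Whitney partition of unity $\{\zeta_j\}$ on $V$, subordinate to balls $B_j=B(x_j,d_V(x_j)/2)$ of bounded overlap, with $|\nabla\zeta_j|\le C/d_V$. Let $\psi_j$ be given by Lemma 5 for $W\cap B_j$, and put $\tilde w=\sum\zeta_j\nabla\psi_j$, extended by zero. Thinness gives
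$$|\tilde w|\le C\varepsilon^{1/n}d_V,\qquad \Big|D\tilde w-\sum\zeta_jD^2\psi_j\Big|\le C\varepsilon^{1/n}\quad\text{a.e. in }V.$$
So $\tilde w$ is $2$-Lipschitz for small $\varepsilon$. Since $\mathcal P$ is convex, $\operatorname{dist}(D\tilde w,\mathcal P)\le C\varepsilon^{1/n}$ a.e. in $W$.

Let $\kappa$ be a smooth probability density supported in the unit ball. For small $\sigma>0$ put
$$w(x)=\int\tilde w\big(x+\sigma\rho_W(x)y\big)\kappa(y)\,dy.$$
Then $w$ is $3$-Lipschitz and $|w|\le C\varepsilon^{1/n}d_V$. For $x\in W$ the integral involves only points of $W$. Differentiating it and using convexity again gives
$$\operatorname{dist}(Dw(x),\mathcal P)\le C(\varepsilon^{1/n}+\sigma).$$

For higher derivatives at $x_0\in W$, put $r=\sigma\rho_W$ and write
$$w(x)-\tilde w(x_0)=\int\big(\tilde w(z)-\tilde w(x_0)\big)\,r(x)^{-n}\kappa\Big(\frac{z-x}{r(x)}\Big)dz.$$
Differentiating the kernel gives $|D^kw(x_0)|\le C_{k,\sigma}d_W(x_0)^{1-k}$. It remains to take $\varepsilon$ and $\sigma$ small in terms of $\tau$.

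*Proof for $\mathcal C_\xi$.* Choose $\zeta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\zeta(\cdot+j)^2=2$. On $V$ put
$$\zeta_j=\zeta(\log_2\rho_V+j),\qquad\theta_j=2^j\,\xi\cdot x/\sigma,\qquad S=\sum_j\zeta_j\cos\theta_j.$$
At each point at most two $\zeta_j$ are nonzero, and their indices are consecutive. Hence $|S|\le2$ and
$$S^2-1=\tfrac12\sum_j\zeta_j^2\cos2\theta_j+\sum_j\zeta_j\zeta_{j+1}(\cos\theta_j+\cos3\theta_j).$$
In the sums for $S$ and $S^2-1$, replace each $\cos l\theta_j$ by $\sigma2^{-j}l^{-1}\sin l\theta_j$. This defines the two components of $w$, which we extend by zero.

Since $2^{-j}$ is comparable to $d_V$ on the support of $\zeta_j$, on $V$ we have
$$|w|\le C\sigma d_V,\qquad \left|Dw-\begin{pmatrix}S\\S^2-1\end{pmatrix}\xi^T\right|\le C\sigma,\qquad |D^kw|\le C_{k,\sigma}d_V^{1-k}.$$
Take $\sigma$ small, and note that $d_W\le d_V$. ∎

## 3. A measure of dilatation that can always be lowered

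Let $\mathcal G$ be the set of $n\times n$ matrices with positive determinant. Call a function on $\mathcal G$ *homogeneous* if it is invariant under $A\mapsto sA$ for $s>0$.

Fix a smooth even function $\phi$ that vanishes on $[-\eta/2,\eta/2]$ and has $\phi''>0$ elsewhere. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $A^TA$, put
$$\Phi(A)=\min_{c\in\mathbb R}\sum_i\phi(\log\lambda_i-c).$$
This function is continuous and homogeneous, and $\Phi(I)=0$. Its sublevel sets are compact modulo scaling. With $m=\phi(\eta)>0$,
$$\Phi(A)\le m\quad\Longrightarrow\quad H(A)\le e^\eta.\tag{1}$$

The sum equals $\operatorname{tr}\phi(\log(A^TA)-cI)$, which is smooth in $(A,c)$. Where $\Phi(A)>0$, its second derivative in $c$ is positive. By the implicit function theorem, $\Phi$ is smooth on $\{\Phi>0\}$. There we define a matrix $P(A)$ and a quadratic form $Q_A$ by
$$\Phi(A(I+X))=\Phi(A)+\operatorname{tr}(P(A)^TX)+Q_A(X)+O(|X|^3).\tag{2}$$
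Both are smooth and homogeneous in $A$. For $X=a\xi^T$ the linear term is $a\cdot P(A)\xi$.

**Lemma 7.** *If $\Phi(A)>0$ and $P(A)$ is singular, there are $a,\xi\in\mathbb R^n$ with*
$$P(A)\xi\ne0,\qquad a\cdot P(A)\xi=0,\qquad Q_A(a\xi^T)<0.$$

*Proof.* After scaling and rotating, assume that $A^TA=\Lambda=\operatorname{diag}(\lambda_i)$ and that the minimizing $c$ is $0$. Put $h(\lambda)=\phi(\log\lambda)$ and $h_i=h'(\lambda_i)$. The function
$$\Psi(X)=\operatorname{tr}h\big((I+X)^T\Lambda(I+X)\big)$$
is at least $\Phi(A(I+X))$, with equality at $X=0$. Hence $P(A)=\operatorname{diag}(2\lambda_ih_i)$, and $Q_A$ is at most the quadratic part of $\Psi$.

Minimality in $c$ gives $\sum\lambda_ih_i=0$. The $h_i$ are not all zero, since $\Phi(A)>0$. One of them is zero, since $P(A)$ is singular. Relabel so that $h_1>0$, $h_2=0$ and $h_3<0$. By the choice of $\phi$,
$$\lambda_1>\lambda_2>\lambda_3,\qquad h''(\lambda_2)=0.$$

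For symmetric $Z$ we have the standard expansion
$$\operatorname{tr}h(\Lambda+Z)=\operatorname{tr}h(\Lambda)+\sum_ih_iZ_{ii}+\tfrac12\sum_{i,k}\mu_{ik}Z_{ik}^2+O(|Z|^3).$$
Here $\mu_{ik}=(h_i-h_k)/(\lambda_i-\lambda_k)$, read as $h''(\lambda_i)$ when $\lambda_i=\lambda_k$.

For $X=a\xi^T$ and $b=\Lambda a$, the perturbation is $Z=b\xi^T+\xi b^T+(a\cdot b)\xi\xi^T$. Therefore
$$Q_A(a\xi^T)\le\Big(\sum_i\frac{b_i^2}{\lambda_i}\Big)\sum_ih_i\xi_i^2+\tfrac12\sum_{i,k}\mu_{ik}(b_i\xi_k+b_k\xi_i)^2.$$
For $s,\theta>0$ choose
$$\xi=e_2+s\Big(\frac{\theta e_1}{\sqrt{h_1}}+\frac{e_3}{\sqrt{|h_3|}}\Big),\qquad b=e_2-s\Big(\frac{e_1}{\theta\sqrt{h_1}}+\frac{e_3}{\sqrt{|h_3|}}\Big).$$
Then $P(A)\xi\ne0$, and $a\cdot P(A)\xi=2\sum h_ib_i\xi_i=2s^2(-1+1)=0$. Since $\mu_{22}=0$,
$$Q_A(a\xi^T)\le s^2\left[\frac{\theta^2-1}{\lambda_2}+\frac{(\theta-\theta^{-1})^2}{\lambda_1-\lambda_2}\right]+O(s^4).$$
The bracket is negative for $\theta$ slightly less than $1$. Fix such a $\theta$ and take $s$ small. ∎

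**Lemma 8.** *Let $m_0\ge m$ and $\mathcal K=\{m/2\le\Phi\le m_0\}$. There are available sets $\mathcal Y_1,\dots,\mathcal Y_N$, smooth homogeneous functions $\chi_i:\mathcal G\to[0,1]$ with $\sum\chi_i^2\ge1$ on $\mathcal K$, and a constant $C$ with the following property. For all small $t>0$ there are smooth matrix-valued functions $T_{i,t}$ on $\mathcal G$ such that $T_{i,t}(I)=0$, $|T_{i,t}|\le Ct$, and*
$$\Phi\big(A(I+T_{i,t}(A)Y)\big)\le\Phi(A)-\tfrac12t^2\chi_i(A)^2\qquad(A\in\mathcal G,\ Y\in\mathcal Y_i).\tag{3}$$

*Proof.* Fix $A_0\in\mathcal K$. Let $\chi$ be a smooth homogeneous cutoff that equals $1$ near $A_0$. We take its support, modulo scaling, in a small compact neighbourhood of $A_0$ inside $\{\Phi>0\}$.

*Case 1: $P(A_0)$ is invertible.* Take $\mathcal Y=\mathcal P$ and $T_t=-t^2\chi^2(P^T)^{-1}$. By (2), the change in $\Phi$ is
$$-t^2\chi^2\operatorname{tr}Y+O(t^4\chi^4),$$
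and $\operatorname{tr}Y\ge1$.

*Case 2: $P(A_0)$ is singular.* Take $a,\xi$ from Lemma 7. Near $A_0$ the vector $p(A)=P(A)\xi$ is nonzero. Project $a$ onto $p(A)^\perp$ and rescale. This gives a smooth homogeneous vector $a(A)$ with
$$a(A)\cdot p(A)=0,\qquad Q_A(a(A)\xi^T)=-1.$$
Take $\mathcal Y=\mathcal C_\xi$, and let $T_t$ have the two columns $t\chi\,a(A)$ and $t^2\chi^2p/|p|^2$. By (2), the change in $\Phi$ is
$$t^2\chi^2(S^2-1)-t^2\chi^2S^2+O(t^3\chi^3)=-t^2\chi^2+O(t^3\chi^3).$$

In both cases we put $T_t=0$ off the support of $\chi$. The error terms are uniform, so (3) holds for small $t$. By compactness, finitely many of the sets $\{\chi=1\}$ cover $\mathcal K$. ∎

## 4. Proof of Theorem 3

Let $\mathbf L=(L_1,L_2,\dots)$. Call $f$ *$\mathbf L$-regular on $V$* if it is an $L_1$-bi-Lipschitz homeomorphism of $\mathbb R^n$ that is smooth on $V$, with $J_f>0$ and $|D^kf|\le L_kd_V^{1-k}$ there for all $k\ge1$.

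**Lemma 9.** *Let $\mathcal Y$ be an available set of $q\times n$ matrices, with constant $M$. Let $T:\mathcal G\to\mathbb R^{n\times q}$ be smooth with $|T|\le1/(4M)$. For all $\mathbf L$ and $\delta>0$ there are $\varepsilon\in(0,1)$ and $\mathbf L'$ with the following property. If $f$ is $\mathbf L$-regular on $V$ and $W$ is $\varepsilon$-thin in $V$, there is a map $\tilde f$, $\mathbf L'$-regular on $W$, such that:*

- *$\tilde f(x)=f(x)$ if $x\notin V$, or if $x\in V$ and $T(Df(x))=0$;*
- *for each $x\in W$ there is $Y\in\mathcal Y$ with $|D\tilde f(x)-A(I+T(A)Y)|\le\delta$, where $A=Df(x)$.*

*Proof.* Let $\tau$ be small, and take $\varepsilon$ and $w$ from the definition of availability. Put $v=T(Df)w$ on $V$ and $v=0$ elsewhere.

On $V$, the matrix $Df$ stays in a compact subset of $\mathcal G$ determined by $L_1$. The chain rule gives $|D^k(T\circ Df)|\le C_kd_V^{-k}$. Consequently
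$$|v|\le\tau d_V/4,\qquad |Dv-T(Df)Dw|\le C\tau.$$
The second bound holds a.e. in $V$ and everywhere in $W$, with $C$ independent of $\tau$.

For small $\tau$ the map $v$ is therefore $\frac12$-Lipschitz. So $g=\mathrm{id}+v$ is a $2$-bi-Lipschitz homeomorphism of $\mathbb R^n$, with $J_g>0$ on $W$. Put $\tilde f=f\circ g$. The first assertion is clear.

For $x\in W$ we have $D\tilde f(x)=Df(g(x))(I+Dv(x))$. The bounds on $v$ and $D^2f$ give $|Df(g(x))-Df(x)|\le C\tau$. The second assertion follows once $\tau$ is fixed small enough, depending only on $\mathcal Y,T,\mathbf L,\delta$.

Finally, use $d_W\le d_V$ and $|w|\le d_V$. The Leibniz rule gives $|D^kg|\le C'_kd_W^{1-k}$ on $W$. Since $d_V(g(x))\ge d_W(x)/2$, the chain rule gives $|D^k\tilde f|\le L'_kd_W^{1-k}$. None of these constants depends on $f$, $V$ or $W$. ∎

*Proof of Theorem 3.* Apply Lemma 8 with $m_0=\max(m,\sup\Phi(Df_0))$. Choose $C_0$ so that $|T_{i,t}(A)Y|\le(C_0-1)t$ for all $i$, $A$ and $Y\in\mathcal Y_i$. Call $A'\in\mathcal G$ an *$i$-successor* of $A$ if
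$$|A^{-1}A'-I|\le C_0t,\qquad\Phi(A')\le\Phi(A)-\tfrac12t^2\chi_i(A)^2+t^3.$$

**One round.** Suppose $\Phi(A_0)\le m_0$ and $A_i$ is an $i$-successor of $A_{i-1}$ for $i=1,\dots,N$. We claim that, for all sufficiently small $t$,
$$\Phi(A_N)\le\max\big(m,\ \Phi(A_0)-t^2/8\big).\tag{4}$$

If $\Phi(A_0)\le m/2$, then $\Phi(A_N)\le m/2+Nt^3\le m$. Otherwise $A_0\in\mathcal K$. Then $\chi_i(A_{i-1})=\chi_i(A_0)+O(t)$ uniformly, so $\sum_i\chi_i(A_{i-1})^2\ge\frac12$. Hence $\Phi(A_N)\le\Phi(A_0)-t^2/4+Nt^3$. This proves (4).

Fix $t$ so small that (3) and (4) hold and that Lemma 9 applies to each pair $(\mathcal Y_i,T_{i,t})$. Put $J=N\lceil8m_0/t^2\rceil$. Let $i(j)\in\{1,\dots,N\}$ be congruent to $j$ modulo $N$.

**The constants, chosen forwards.** Choose $\mathbf L^0$ so that $f_0$ is $\mathbf L^0$-regular on every $V$ with $d_V\le1$. For $j=1,\dots,J$, apply Lemma 9 to $(\mathcal Y_{i(j)},T_{i(j),t})$ and $\mathbf L^{j-1}$. Take $\delta$ so small that its conclusion makes $D\tilde f(x)$ an $i(j)$-successor of $Df(x)$. This is possible by (3), because $Df(x)$ lies in a compact set determined by $\mathbf L^{j-1}$. We obtain $\varepsilon_j$ and $\mathbf L^j$, all independent of $U$.

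**The sets, chosen backwards.** By Lemma 4 there are bounded open sets
$$U=V_J\subset V_{J-1}\subset\dots\subset V_0$$
such that $V_j$ is $\varepsilon_j$-thin in $V_{j-1}$ and $|V_0|\le|U|\prod_j5^n/\varepsilon_j$. If $|U|$ is small enough, then $d_{V_0}\le1$.

**The maps.** Lemma 9 now produces $f_1,\dots,f_J$, with $f_j$ being $\mathbf L^j$-regular on $V_j$. Put $f=f_J$. Its bi-Lipschitz constant is independent of $U$.

Property 1 passes from $f_{j-1}$ to $f_j$ because $T_{i,t}(I)=0$. Property 3 holds because $f=f_0$ off $V_0$. A point $x\in U$ lies in every $V_j$, so $Df_j(x)$ is an $i(j)$-successor of $Df_{j-1}(x)$ for every $j$. Applying (4) $J/N$ times gives $\Phi(Df(x))\le m$. Now (1) gives property 2. ∎

## 5. Proof of Theorem 1

Say that a map is *$\eta$-good off $E$* if it is a smooth diffeomorphism with $H(Df)\le e^\eta$ on $\mathbb R^n\setminus E$.

Fix a model map $f_0$ as in Theorem 3 and a density point $x$ of a compact set $E$. For a small ball $B=B(x,r)$, apply Theorem 3, rescaled to $B$, with $U=B(x,2r)\setminus E$. We obtain a $C(f_0,\eta)$-bi-Lipschitz map $g_B$ such that:

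- $g_B$ is the identity outside $B$;
- $g_B$ is $\eta$-good off $E$;
- $g_B$ equals the rescaled model outside a set of measure $o(|B|)$ as $r\to0$.

### Part (a)

**Squeezing step.** *Let $E$ be compact, $\eta,\delta>0$ and $0<r\le1$. There are a bi-Lipschitz map $G$, $\eta$-good off $E$, and a compact $S\subset E$ with $|E\setminus S|<\delta$ and $|G(S)|<\delta$. The map $G$ is the identity outside finitely many disjoint balls of radius less than $r$ centred on $E$, and it preserves each of them.*

To prove this, let $\beta$ be small and take a radial model mapping $B(0,1-\beta)$ into $B(0,\beta)$. Consider the balls $B$ of radius less than $r$, centred at density points, for which $g_B$ exists and differs from the model on a set of measure at most $\beta|B|$. By Vitali's theorem, finitely many of them, with disjoint closures, cover $E$ up to measure $\beta$. Their total volume is at most $C_E=|\{\operatorname{dist}(\cdot,E)\le1\}|$.

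Let $G=g_B$ on each chosen ball, and let $G$ be the identity elsewhere. Let $S'$ consist of the points of $E$ in the concentric balls $(1-\beta)B$ at which $G$ equals the model. Then
$$|E\setminus S'|\le\beta+(n+1)\beta C_E,\qquad|G(S')|\le\beta^nC_E.$$
For small $\beta$, a large compact subset of $S'$ serves as $S$.

**Iteration.** Put $F_0=\mathrm{id}$. Suppose $F_{k-1}$ has been constructed and is $\Lambda_{k-1}$-bi-Lipschitz. Apply the squeezing step to $F_{k-1}(E)$, with $2^{-k}\eta$ in place of $\eta$, a small $\delta$, and radius bound $r_k$. This gives $F_k=G_k\circ F_{k-1}$ and a compact $S_k\subset E$ with
$$|E\setminus S_k|<2^{-k},\qquad|F_k(S_k)|<2^{-k}.$$
Choose $\sigma_k>0$ so that the closed $\sigma_k$-neighbourhood of $F_k(S_k)$ has measure less than $2^{-k}$. At step $k$ we require
$$\Lambda_{k-1}r_k\le2^{-k},\qquad 2r_k\le2^{-k}\sigma_j\quad(j<k).$$

We have $|F_k-F_{k-1}|\le2r_k$ and $|F_k^{-1}-F_{k-1}^{-1}|\le2\Lambda_{k-1}r_k$. So $F_k$ converges uniformly to a homeomorphism $f$.

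Also $F_k(x)=F_{k-1}(x)$ when $\operatorname{dist}(x,E)\ge2^{-k}$. Thus the sequence is locally eventually constant off $E$. Since $H(AB)\le H(A)H(B)$, the limit is $\eta$-good off $E$.

Finally, $|f-F_j|\le\sigma_j$, so $|f(S_j)|<2^{-j}$. Hence $\bigcup_k\bigcap_{j\ge k}S_j$ has full measure in $E$, and its image is null. Quasiconformal maps and their inverses preserve null sets [Vä, Theorem 33.2], so $f$ is not quasiconformal.

### Part (b)

Choose distinct density points $x_k$ of $E$ converging to a point of $E$ different from all of them. For each $k$ choose a model whose linear dilatation exceeds $k$ on a nonempty open set. Let $C_k\ge1$ be its constant in Theorem 3.

Choose balls $B_k$ centred at $x_k$, with disjoint closures, so small that
$$|B_k|\exp(kC_k^{2n})\le2^{-k}$$
and $H(Dg_{B_k})>k$ on a set of positive measure. The latter is possible because two Lipschitz maps have the same derivative a.e. on the set where they agree.

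Let $f=g_{B_k}$ on $B_k$, and let $f$ be the identity elsewhere. This is a homeomorphism that is $\eta$-good off $E$, and it is not quasiconformal. On $B_k$ we have $|Df|\le C_k$ and $|Df|^n/J_f\le C_k^{2n}$. The bound on $|B_k|$ shows that $\sum(g_{B_k}-\mathrm{id})$ converges in $W^{1,p}$ for every $p<\infty$. It also gives the exponential integrability. ∎

## 6. Proof of Theorem 2

The complement of $E$ will contain a lattice of linked rings at a sequence of scales tending to zero. A function can take unrelated values on two linked rings, but a homeomorphism cannot pull them apart.

### 6.1. A periodic link

Let $\nu=e_1+\dots+e_n$ and $\Delta=\{x\in\nu^\perp:|x|\le1/4\}$. Let $\Sigma$ be the $(n-2)$-sphere bounding the disc $\Delta$. It is connected because $n\ge3$.

Consider the circle with diameter $[0,e_i]$ in the plane spanned by $e_i$ and $e_{i+1}$, with indices taken mod $n$. It crosses $\nu^\perp$ transversally, exactly at $0$ and $(e_i-e_{i+1})/2$. It crosses $e_i+\nu^\perp$ transversally, exactly at $e_i$ and $(e_i+e_{i+1})/2$. So it meets each of $\Delta$ and $\Delta+e_i$ exactly once, and has linking number $\pm1$ with both $\Sigma$ and $\Sigma+e_i$. This persists under small perturbations.

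Shrink each of these circles slightly, so that its integer translates are disjoint. Then translate the circles, one after another, by small generic vectors. The difference set of a circle and a sphere $\Sigma+z$, or of two circles, has dimension at most $n-1$. We therefore obtain circles $\gamma_1,\dots,\gamma_n$ such that:

- all integer translates of $\Sigma,\gamma_1,\dots,\gamma_n$ are pairwise disjoint;
- $\gamma_i$ is contractible neither in $\mathbb R^n\setminus\Sigma$ nor in $\mathbb R^n\setminus(\Sigma+e_i)$.

Call these translates *rings*. By periodicity, there is $\beta\in(0,1/8)$ such that their closed $\beta$-neighbourhoods are pairwise disjoint smooth tubes. Let $L$ be the union of the tubes. Let $\mathsf G$ be the set of points with at least one integer coordinate. Put
$$Z=\partial L\cup(\mathsf G\setminus L).$$

The set $Z$ is closed and misses the open tubes. Each component of $\mathbb R^n\setminus Z$ is an open tube or lies in a unit cube, so it has diameter at most $\sqrt n$. Locally, $Z$ lies in finitely many smooth hypersurfaces. Hence, within any fixed bounded set, the closed $\delta$-neighbourhood of $Z$ can be covered by $O(\delta^{1-n})$ sets of diameter $\delta$.

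Choose a point in each component of $\mathbb R^n\setminus Z$, and let $p(x)$ be the point chosen in the component of $x$. Define
$$\pi_\delta(x)=x+\min\big(1,\operatorname{dist}(x,Z)/\delta\big)\,(p(x)-x),$$
with $\pi_\delta(x)=x$ on $Z$. This map is Lipschitz and moves points by at most $\sqrt n$. It is locally constant where $\operatorname{dist}(x,Z)>\delta$.

### 6.2. The set and the function

Let $E_0=[0,1]^n$. Let $u_0$ be a Lipschitz function vanishing off $E_0$, with $\int u_0=2$. We construct decreasing compact sets $E_k$ with $|\partial E_k|=0$, and Lipschitz functions $u_k$, such that
$$u_k=u_{k-1}\ \text{ off }E_{k-1},\qquad|u_k-u_{k-1}|\le2^{-k},\qquad\int_{E_{k-1}\setminus E_k}\big(e^{|\nabla u_k|}-1\big)\le2^{-k-1}.\tag{5}$$

Let $\ell$ be the Lipschitz constant of $u_{k-1}$, and let $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus E_{k-1})$. For parameters $s,\delta,\alpha>0$ put
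$$\Pi(x)=x+\min\big(1,d(x)/s\big)\big(s\pi_\delta(x/s)-x\big),\qquad u_k=u_{k-1}\circ\Pi,$$
$$O=\{\operatorname{dist}(\cdot,sZ)>s\delta\},\qquad O'=\{\operatorname{dist}(\cdot,\mathsf G/k)<\alpha\},\qquad E_k=E_{k-1}\setminus(O\cup O').$$
Positive level sets of distance functions are null, so $|\partial E_k|=0$. The function $u_k$ is Lipschitz, equals $u_{k-1}$ off $E_{k-1}$, and satisfies $|u_k-u_{k-1}|\le\ell s\sqrt n$.

On $O$ the map $\pi_\delta(x/s)$ is locally constant. Hence $\Pi$ is locally $(1+\sqrt n)$-Lipschitz on $O$, and locally constant on $O\cap\{d>s\}$. Therefore
$$\int_{E_{k-1}\cap O}\big(e^{|\nabla u_k|}-1\big)\le e^{(1+\sqrt n)\ell}\,\big|\{x\in E_{k-1}:d(x)\le s\}\big|.\tag{6}$$
The right side does not depend on $\delta$. It tends to $0$ with $s$, because $|\partial E_{k-1}|=0$.

Choose the parameters in the following order.

1. Take $s=s_k\le1/k$ so that $\ell s\sqrt n\le2^{-k}$ and the right side of (6) is at most $2^{-k-2}$.
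2. Take $\delta=\delta_k<\beta/2$ so small that $E_0\setminus O$ is covered by $N_k$ sets of diameter $r=s\delta$, with $N_k(\omega(r)+r^n)\le1/k$. This is possible because $\omega(r)=o(r^{n-1})$.
3. The Lipschitz function $u_k$ is now fixed. Take $\alpha$ so small that $\int_{E_0\cap O'}(e^{|\nabla u_k|}-1)\le2^{-k-2}$.

This proves (5). Put $E=\bigcap E_k$ and $u=\lim u_k$. By the second choice, $|E|=\mathcal H^\omega(E)=0$. The set $E$ misses every grid $\mathsf G/k$, so it is totally disconnected.

The function $u$ is continuous, vanishes off $E_0$, and has $\int u\ge1$. It equals $u_k$ on the open set $\mathbb R^n\setminus E_k$. So it is locally Lipschitz off $E$, and
$$\int_{\mathbb R^n\setminus E}\big(e^{|\nabla u|}-1\big)\le\tfrac12.$$
Thus $u\in W^{1,p}(\mathbb R^n\setminus E)$ for all $p<\infty$.

If $u$ were in $W^{1,1}_{\rm loc}(\mathbb R^n)$, then integration along lines and $|E|=0$ would give
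$$1\le\int|u|\le\int|\partial_1u|\le\tfrac12.$$
So $E$ is not $W^{1,p}$-removable for any $p<\infty$. By [N24, Theorem 1.4], it is not CNED.

### 6.3. Quasiconformal removability

Let $f$ be a homeomorphism of $\mathbb R^n$ that is $K$-quasiconformal off $E$. For every ball $B$,
$$\int_{B\setminus E}|Df|^n\le K|f(B)|<\infty.\tag{7}$$

We use Gehring's oscillation estimate [Ge]: a homeomorphism $f$ in $W^{1,n}(B(x,2r))$ satisfies
$$\big(\operatorname{diam}f(B(x,r))\big)^n\le C\int_{B(x,2r)}|Df|^n.\tag{8}$$
Indeed, $\operatorname{diam}f(B(x,r))\le\operatorname{diam}f(\partial B(x,t))$ for $r<t<2r$. One applies Morrey's inequality on these spheres and integrates in $t$.

Let $s=s_k$. Since $\delta_k<\beta/2$, the set $E$ misses the open $s\beta/2$-neighbourhood of $sX$ for every ring $X$. Cover the connected set $sX$ by a bounded number of balls of radius $s\beta/4$ centred on it, and apply (8). For $z\in\mathbb Z^n$ and $X\in\{\Sigma+z,\ \Sigma+z+e_i,\ \gamma_i+z\}$, we obtain
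$$\big(\operatorname{diam}f(sX)\big)^n\le C\int_{B(sz,2s)\setminus E}|Df|^n,\tag{9}$$
with $C$ independent of $k$ and $z$.

The convex hull of $f(s(\gamma_i+z))$ meets $f(s(\Sigma+z))$. Otherwise we could contract the image curve inside its convex hull and apply $f^{-1}$, which would contract $\gamma_i$ in $\mathbb R^n\setminus\Sigma$. For the same reason, the hull meets $f(s(\Sigma+z+e_i))$.

A set and its convex hull have the same diameter. Fix $x_*\in\Sigma$. The triangle inequality and (9) now give
$$\big|f(s(x_*+z+e_i))-f(s(x_*+z))\big|^n\le C\int_{B(sz,2s)\setminus E}|Df|^n.\tag{10}$$

Let $g_k$ be the piecewise multilinear interpolant of $f$ on the lattice $s_k(x_*+\mathbb Z^n)$. On each lattice cube, $\int|Dg_k|^n$ is at most a constant times the sum of the left sides of (10) over the edges of that cube. The balls $B(sz,2s)$ have bounded overlap. So, for each $R$ and all large $k$,
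$$\int_{B(0,R)}|Dg_k|^n\le C\int_{B(0,R+1)\setminus E}|Df|^n.$$
The right side is finite by (7) and does not depend on $k$.

Since $g_k\to f$ locally uniformly, weak compactness gives $f\in W^{1,n}_{\rm loc}(\mathbb R^n)$. Since $|E|=0$, the inequality $|Df|^n\le K|J_f|$ holds a.e. in $\mathbb R^n$. Hence $f$ is $K$-quasiconformal, and $E$ is QC-removable. ∎
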